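\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\pt}{\partial_t}
\newcommand{\pr}{\partial_r}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
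\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bs}{b^\sharp}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the $t^{-5/6}$ relaxation law for the BPS monopole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $SU(2)$ Yang-Mills-Higgs equations near the BPS monopole, for small, smooth, compactly supported perturbations of hedgehog form. Simulations of Fodor and R\'acz and a formal linear analysis of Forg\'acs and Volkov predict that the monopole pulsates at the mass of the vector boson with an amplitude of order $t^{-5/6}$.

We prove this law for the nonlinear equations, in the sense of mean squares in time, and we determine the leading term. It is a single threshold mode, multiplied by an explicit series of echoes and by a nonlinear phase of at most logarithmic size. One step of the proof uses a Darboux factorization, as in the approach of L\"uhrmann and Schlag to the threshold resonance of the 1D cubic Klein-Gordon soliton.
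\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

We consider the $SU(2)$ Yang-Mills-Higgs equations on $\R^{1+3}$ with vanishing Higgs self-coupling. For fields of hedgehog form
\[
 A_0=0,\qquad A_i^k=\epsilon_{kij}\frac{x^j}{r^2}\bigl(1-w(t,r)\bigr),\qquad \Phi^k=\frac{x^k}{r}h(t,r),
\]
they reduce to
\begin{equation}\label{ymh}
 w_{tt}-w_{rr}+\frac{w(w^2-1)}{r^2}+h^2w=0,\qquad h_{tt}-h_{rr}-\frac2rh_r+\frac{2w^2}{r^2}h=0.
\end{equation}
The conserved energy
\[
 \int_0^\infty\Bigl(w_t^2+w_r^2+\frac{r^2}2(h_t^2+h_r^2)+w^2h^2+\frac{(1-w^2)^2}{2r^2}\Bigr)\ud r
\]
is minimized, subject to $w(0)=h(\infty)=1$, by the Bogomolny-Prasad-Sommerfield (BPS) monopole \cite{Bo,PS}
\[
 W(r)=r\sigma(r),\qquad H(r)=\coth r-\frac1r,\qquad \sigma(r):=\frac1{\sinh r}.
\]
We write $w=W+a$ and $h=H+\sqrt2\,b/r$. The perturbation $y=(a,b)$ satisfies
\begin{equation}\label{pert}
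 (\pt^2+L)y=N(y),\qquad L=-\pr^2+\begin{pmatrix}U&\kappa\\ \kappa&2\sigma^2\end{pmatrix},\qquad U=H^2+3\sigma^2-\frac1{r^2},\qquad \kappa=\sqrt8\,\sigma H,
\end{equation}
where
\[
 N_1=-\frac{\sqrt8Hab}r-\frac{\sigma(3a^2+2b^2)}r-\frac{a^3+2ab^2}{r^2},\qquad N_2=-\frac{\sqrt2\,ha^2}r-\frac{4\sigma ab}r.
\]

Up to terms of size $O(e^{-r})$, the operator $L$ equals $\operatorname{diag}(-\pr^2+1-2/r,\,-\pr^2)$. Far from the core, $a$ is thus a massive wave in an attractive Coulomb field and $b$ is a free massless wave. Massive waves of frequency less than $1$ cannot escape. They lose energy only when they pass through the core, where part of them is converted into massless waves.

Fodor and R\'acz \cite{FR1,FR2} found numerically that an excited monopole settles into a pulsation whose frequency tends to $1$ and whose amplitude decays like $t^{-5/6}$. The power radiated at retarded time $u$ decays like $u^{-5/3}$. Forg\'acs and Volkov \cite{FV} obtained these exponents by formally summing over the quasinormal modes of $L$, assuming that nonlinear effects eventually become negligible. This work proves the law for small solutions of \eqref{pert}.

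To state the result, let $u^+(r)=i\pi\sqrt{2r}\,H^{(1)}_1(\sqrt{8r})$, with $H_1^{(1)}$ the Hankel function, and let $u^-=\overline{u^+}$. These are the outgoing and incoming solutions of $u''+2u/r=0$. By Lemma~\ref{lem:resolvent} there is exactly one solution of $L\Psi=\Psi$ that is $O(r^2)$ at the origin and has the form
\[
 \Psi=\bigl(u^--\fs u^+,\ \ft e^{ir}\bigr)+O(e^{-r/2}),\qquad r\to\infty.
\]
Moreover, $|\ft|^2=2\pi(1-|\fs|^2)>0$. We set $c_0=3^{-1/2}(2\pi)^{-7/6}e^{-i\pi/4}$ and
\[
 \Theta(t)=t^{-\frac56}\sum_{q\ge1}q^{\frac13}\fs^{q-1}\exp\Bigl(\frac{3i}2(2\pi q)^{\frac23}t^{\frac13}\Bigr),\qquad \Sigma=\frac34\sum_{q\ge1}q^{\frac23}|\fs|^{2q-2}.
\]

\begin{theorem}\label{thm:main}
There is an integer $M$ such that for every $R_0>0$ there exists $\eps_0>0$ with the following property. Let $r^{-2}(y_0,y_1)$ be smooth radial functions on $\R^5$, supported in $r\le R_0$, with
\[
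 \eps:=\|r^{-2}(y_0,y_1)\|_{H^{M+1}\times H^M(\R^5)}\le\eps_0.
\]
Then the solution of \eqref{pert} with data $(y_0,y_1)$ is global, and for all $R,T\ge1$,
\begin{equation}\label{thm1}
 \int_T^\infty\!\int_0^R\bigl(|y|^2+|\partial y|^2\bigr)\ud r\ud t\le C_R\,\eps^2\,T^{-\frac23}.
\end{equation}
There exist a real function $\theta$ with $|\theta(t)|\le C\eps^2\log(2+t)$ and a number
\begin{equation}\label{amp}
 \cA=c_0\int_0^\infty\Psi\cdot(y_1-iy_0)\ud r+O(\eps^2)
\end{equation}
such that $y_\infty:=\Re\bigl(\cA\,e^{-it-i\theta(t)}\Theta(t)\Psi(r)\bigr)$ satisfies, for every $R$,
\begin{equation}\label{thm2}
 \int_T^\infty\!\int_0^R\bigl(|y-y_\infty|^2+|\partial(y-y_\infty)|^2\bigr)\ud r\ud t=o\bigl(T^{-\frac23}\bigr),\qquad T\to\infty.
\end{equation}
Finally, the radiation field $g(u)=\lim_{r\to\infty}b_t(u+r,r)$ exists, and
\begin{equation}\label{thm3}
 T^{\frac23}\int_T^\infty\!\int_0^R|y|^2\ud r\ud t\to\Sigma|\cA|^2\|\Psi\|^2_{L^2(0,R)},\qquad T^{\frac23}\int_T^\infty g(u)^2\ud u\to\Sigma|\cA|^2|\ft|^2.
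\end{equation}
\end{theorem}

Here and below the dot product is bilinear.

\begin{remark}
The rate is sharp. The integral in \eqref{amp} vanishes only on a subspace of real codimension two. For data outside this subspace, all sufficiently small non-zero multiples have $\cA\ne0$.
\end{remark}

\begin{remark}
The remainder in \eqref{thm2} is measured in $L^2_t$, and we do not prove the rate $t^{-5/6}$ pointwise in time. The simulations in \cite{FR1} also cover large perturbations, which remain open.
\end{remark}

\subsection{References}

Global existence for the Yang-Mills-Higgs equations is due to Eardley-Moncrief \cite{EM}, see Burzlaff-O'Murchadha \cite{BO} for monopole backgrounds. Stuart \cite{St} justified the geodesic approximation for slowly moving monopoles. The spectrum of the linearized operator and its super-symmetric factorization were studied by Bais-Troost \cite{BT} and Russell-Schroers \cite{RS}. For the self-dual abelian Higgs vortex, equivariant asymptotic stability with decay rates was recently proved in \cite{LPPSS}. In that problem the threshold is regular and the linearized operator has a single gap eigenvalue. We know of no earlier proof of a decay rate near the monopole.

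The exponent $5/6$ also occurs for linear massive fields outside black holes. It was predicted by Koyama-Tomimatsu \cite{KT}. Pasqualotto, Shlapentokh-Rothman and Van de Moortel \cite{PSV} established it for fixed angular momentum, with a series similar to $\Theta$. Theirs is the closest rigorous result known to us, and it concerns a linear scalar equation. Resolvent bounds at an attractive Coulomb threshold go back to Yafaev \cite{Ya} and Fournais-Skibsted \cite{FS}. The form of the resolvent in Lemma~\ref{lem:resolvent} is familiar from quantum defect theory \cite{Se}. Logarithmic phases for wave-Klein-Gordon systems near the vacuum appear in Ionescu-Pausader \cite{IP}.

Also related is the work of L\"uhrmann and Schlag \cite{LS} on the soliton of the 1D focusing cubic Klein-Gordon equation. They factor the linearized operator by Darboux transformations and isolate the slow local decay in one threshold mode. They exploit the better decay of expressions that vanish at the threshold. Following Germain-Pusateri \cite{GP}, they also resolve singular frequencies on a time-dependent scale. We follow them in using a Darboux factorization, and the other ideas have analogues in our proof. The combination of Darboux transformations with virial identities is inspired by \cite{KMM}, and vector fields and normal forms for Klein-Gordon equations go back to \cite{Kl,Sh}.

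\subsection{Main difficulties}

\subsubsection{Infinitely many resonances}
Without the coupling $\kappa$, the operator $L$ would have infinitely many eigenvalues accumulating at $1$. One has to show that all of them dissolve, uniformly up to the threshold. The Coulomb tail prevents a conjugation to the flat operator as in \cite{LS}. We use the Darboux factor to build a multiplier identity instead.

\subsubsection{Long-range nature of the quadratic nonlinearity}
The escaping massive waves lower the Higgs field by an amount of order $\eps^2/t$ inside the light cone. This potential is not integrable in time, and it acts on a wave whose $L^2$ norm does not decay. By contrast, the part of $a$ responsible for the pulsation at time $t$ has $L^2$ norm of order $t^{-1/3}$. The nonlinearity is therefore not a perturbation of the linear flow.

\subsubsection{Waves returning from far away}
A source at distance $R$ contributes to the amplitude $\cA$ with the weight $\|\Psi\|_{L^2(0,R)}\simeq R^{3/4}$. Error terms in the region $r\simeq t$ must decay faster than $t^{-7/4}$ in $L^2$.

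\subsection{Overview of the proof}

Section~\ref{sec:darboux} proves local energy decay for $L$, and Section~\ref{sec:linear} analyzes the threshold. In Section~\ref{sec:transformed} we subtract the Higgs field generated by the massive waves, together with the rescaling of the monopole that it induces. The bootstrap is set up in Section~\ref{sec:bootstrap}, and its first consequences are drawn in Section~\ref{sec:basic}.

In Section~\ref{sec:weighted} we commute the equation with a nonlinear modification of $r\pr\pt+t(\pt^2+1)$. This shows that frequencies away from $\pm1$ decay faster near the core, and that the waves at $(t,r)$ travel with velocity close to $r/t$. In Section~\ref{sec:conclusion} the latter fact lets us remove the long-range potential near the threshold, by a phase correction and a normal form. The remaining terms fall under the linear theory.

\section{Preliminaries}

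\subsection{Notation}

We write $\jr=(1+r^2)^{1/2}$, $\partial=(\pt,\pr)$, $\partial_\pm=\pt\pm\pr$, $\Box=\partial_-\partial_+$, $u=t-r$ and $v=t+r$. The boost and the scaling vector field are
\[
 Z=t\pr+r\pt=\tfrac12(v\partial_+-u\partial_-),\qquad S=t\pt+r\pr=\tfrac12(v\partial_++u\partial_-).
\]
We fix a smooth non-decreasing $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. The notation $r\sim R$ means $R\le\jr<2R$, and sums over $R$ run over $1,2,4,\dots$.

Unless stated otherwise, space-time norms are taken over $t\in I_T:=[T/2,T]$, and $L^pL^q=L^p_tL^q_r$. We let $\|f\|_R$ be the norm of $L^2(I_T\times(0,R))$, and $\|f\|$ the norm of $L^2(I_T\times(0,\infty))$. The expected size of $\|a\|_R/\eps$ is
\[
 \Lambda=\Lambda(R,T):=R^{\frac34}T^{-\frac13}+RT^{-\frac12}.
\]
The energy norm of $z=(a,b)$, vanishing at $r=0$, is $\|z\|_\cE=\|(\partial a,a,\partial b)\|_{L^2_r}$. It controls $z/r$ in $L^2$, and $a$ and $r^{-1/2}z$ in $L^\infty$.

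\subsection{Two elementary estimates}

A \emph{majorant of size $\mu$} is a non-negative function of the form $G_1(t+r)+G_2(t-r)+G_3(t)$ with $\sum\|G_j\|_{L^2(\R)}\les\mu$.

\begin{lemma}\label{lem:ray}
Let $1\le R\le T$, and let $[f]_R$ be the norm of $|f|+|\partial f|+R|(\Box+1)f|$ in $L^2(I_T\times[R/2,4R])$. In the region $\{t\in I_T,\ r\sim R,\ r\ge1\}$, the $L^2$ norm of $f$ on any time slice or null segment is $O(R^{-1/2}[f]_R)$. If $\fg$ is a majorant of size $\mu$, then in this region
\begin{equation}\label{bil}
 \|\fg f\|_{L^1L^2}\les\mu\,[f]_R.
\end{equation}
\end{lemma}

\begin{proof}
Divide $I_T$ into intervals $J$ of length comparable to $R$, and let $[f]_{R,J}$ be the corresponding norms. Multiply $f$ by a cutoff at scale $R$ in $r$. Apply the energy inequality for $\Box+1$, starting at the time in $J$ where the energy is least. The energy and the null fluxes $\int((\partial_\pm f)^2+f^2)$ are then $O(R^{-1}[f]_{R,J}^2)$. Hence
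\[
 \|G(t\pm r)f\|_{L^1(J;L^2)}\les\|G\|_{L^2(J')}[f]_{R,J},
\]
where the intervals $J'$ have bounded overlap. Summing by Cauchy-Schwarz gives \eqref{bil}. For $G_3$ the bound is immediate.
\end{proof}

On an interval of length $1/\delta\ge1$, a function $f(t)$ differs from a solution of $f''+f=0$ by at most $\delta^{-1/2}\|f''+f\|_{L^2}$. On any interval of at least this length we therefore have
\begin{equation}\label{agmon}
 \|f\|_{L^\infty}\les\delta^{\frac12}\|f\|_{L^2}+\delta^{-\frac12}\|f''+f\|_{L^2}.
\end{equation}

\section{Darboux Transformations and Local Energy Decay}\label{sec:darboux}

\subsection{Basic definitions}

We have $W'=-WH$ and $H'=r^{-2}-\sigma^2$. The Darboux transformation $\cD:=W\pr W^{-1}=\pr+H$ therefore satisfies
\begin{equation}\label{darboux}
 -\pr^2+U=\cD^*\cD+2\sigma^2,\qquad W\cD^*f=-\pr(Wf).
\end{equation}
Both diagonal entries of $L$ thus contain the P\"oschl-Teller potential $2\sigma^2$. We also note that $U\gtrsim1$. This follows from $r^2U=(rH)^2+3W^2-1$, since $rH>r-1$, $W$ is decreasing, $W(3/2)>0.7$ and $W(2)>0.55$.

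\begin{lemma}\label{lem:energy}
We have $\|z_t\|_{L^2}^2+\langle Lz,z\rangle\simeq\|z\|_\cE^2$. Under the assumptions of Theorem~\ref{thm:main}, the solution is global, $r^{-2}y$ is smooth on $\R^{1+5}$, and $\sup_t\|y(t)\|_\cE\les\eps$.
\end{lemma}

\begin{proof}
Let $\mathbf Dy=(\cD a+\sqrt2\sigma b,\ b_r-b/r+\sqrt2\sigma a)$, so that $L=\mathbf D^*\mathbf D$. The form $\|\mathbf Dy\|_{L^2}^2$ differs from the coercive form $\int(a_r^2+(1+2r^{-2})a^2+b_r^2+2\sigma^2b^2)$ by a compact form. It is therefore coercive if $\mathbf D$ has no kernel in the energy space.

Two independent solutions of $\mathbf Dy=0$ arise by differentiating the family $w=\mu r/\sinh(\mu r+c)$, $h=\mu\coth(\mu r+c)-1/r$ at $(\mu,c)=(1,0)$. The $c$-derivative is singular like $1/r$ at the origin. The $\mu$-derivative is regular there, but its second component grows like $r$. No non-trivial combination has finite energy.

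Completing squares as in \cite{Bo}, the conserved energy equals
\[
 1+\int_0^\infty\Bigl(|y_t|^2+\bigl|\mathbf Dy+r^{-1}(\sqrt2ab,\ a^2/\sqrt2)\bigr|^2\Bigr)\ud r.
\]
The quadratic terms are $O(\|y\|_\cE^2)$ in $L^2$, so the bound follows by continuity.

The function $r^{-2}y$ solves a semilinear wave system with smooth coefficients on $\R^{1+5}$. For bounded energy norm, its nonlinearity is at most quadratic near the origin, hence energy subcritical. Elsewhere it is Lipschitz from the energy space to $L^2$. The smooth solution therefore continues for all times.
\end{proof}

\subsection{A multiplier identity}

Let $z=(a,b)$ be a real solution of $(\pt^2+L)z=F$. Multiply the first equation by $-\sqrt8Wb$, the second by $2rb_r+\sqrt8Wa$, and add. By \eqref{darboux},
\[
 -W(ab_{rr}+b\,\cD^*\cD a)=-\pr\bigl(W(ab_r-b\,\cD a)\bigr)-2WHab_r.
\]
After multiplication by $\sqrt8$, the last term cancels the coupling term $2r\kappa ab_r$. We obtain
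\begin{equation}\label{identity}
\begin{aligned}
 &\pt\bigl[2rb_rb_t+\sqrt8W(ab_t-ba_t)\bigr]-\pr\bigl[r|\partial b|^2-2r\sigma^2b^2+\sqrt8W(ab_r-b\,\cD a)\bigr]+\mathcal P\\
 &\qquad=(2rb_r+\sqrt8Wa)F_2-\sqrt8WbF_1,
\end{aligned}
\end{equation}
where $\mathcal P=|\partial b|^2-\sigma^2(4r\coth r-6)b^2+8r\sigma^2Ha^2$.

\begin{lemma}\label{lem:pos}
If $b(0)=0$, then $\int_0^R\mathcal P\ud r\gtrsim\int_0^R(|\partial b|^2+e^{-2r}a^2)\ud r$, uniformly in $R>0$.
\end{lemma}

\begin{proof}
Define $r_0$ by $r_0\coth r_0=3/2$. Then $r_0>5/4$, because $e^{5/2}>11$. Since $r\sigma^2(4r\coth r-6)=-2(W^2)'-2r\sigma^2$,
\[
 \int_{r_0}^\infty r\sigma^2(4r\coth r-6)\ud r\le2W(r_0)^2-2r_0(\coth r_0-1)=\tfrac32+2r_0-2r_0^2\le\tfrac78.
\]
Now use $b(r)^2\le r\int_0^Rb_r^2$ and $r\sigma^2H\gtrsim e^{-2r}$.
\end{proof}

\subsection{Local energy decay}

In this subsection all norms are taken over an arbitrary time interval $[t_1,t_2]$. Let $\|f\|_{\rm null}$ be the supremum of the $L^2$ norms of $f$ on null lines. Let $\|\cdot\|_*$ be the norm of $L^1L^2+\jr^{-1}L^2L^2$, and set
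\[
 \|z\|_X=\|z\|_{L^\infty\cE}+\|\jr^{-1}(\partial z,z_1,z/r)\|+\|r^{-\frac32}z\|_1+\|z_1\|_{\rm null}.
\]

\begin{proposition}\label{prop:led}
Finite energy solutions of $(\pt^2+L)z=F$ satisfy $\|z\|_X\les\|z(t_1)\|_\cE+\|F\|_*$.
\end{proposition}

\begin{proof}
By Duhamel's formula, forcing terms in $L^1L^2$ reduce to the case $F=0$. By density we may assume that the data and $F$ are smooth with compact support in $r>0$. Then $z=(a,b)$ is $O(r^2)$ at the origin. Put
\[
 \mathsf X=\|\jr^{-1}(\partial z,a,z/r)\|,\qquad \mathsf K=\|z\|_{L^\infty\cE}+\|\jr F\|.
\]
Call a quantity \emph{negligible} if it is at most $\vartheta\mathsf X+C_\vartheta\mathsf K$ for every $\vartheta>0$.

\smallskip\noindent\emph{Step 1: The massless component.}
Integrate $\partial_+b$ backwards to $t_1$, and $\partial_-b$ forwards to $t_2$, along null lines. In both cases the radius increases. By Minkowski's inequality, for $r\ge R\ge1$,
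\[
 \|\partial b(\cdot,r)\|_{L^2_t}\les\mathsf K+\int_R^\infty\|\Box b(\cdot,\rho)\|_{L^2_t}\ud\rho\les\mathsf K+e^{-R/2}\mathsf X.
\]
Integrate \eqref{identity} over $r\le R'$ and average over $R'\in[R,R+1]$. Lemma~\ref{lem:pos} gives
\[
 \|\partial b\|_R^2+\|e^{-r}a\|_R^2\les C_R\mathsf K(\mathsf K+\mathsf X)+R^5e^{-R}\mathsf X^2.
\]
Take $R$ large and use Hardy's inequality. It follows that $\|\jr^{-1}(\partial b,b/r)\|$ and $\|e^{-r}a\|$ are negligible. So is $\|\jr Pa\|$, where $P:=\Box+U$.

\smallskip\noindent\emph{Step 2: The massive component.}
We use the identity
\begin{equation}\label{virial}
\begin{aligned}
 \int(2\phi f_r+\psi f)Pf&=\frac{\mathrm d}{\mathrm dt}\int f_t(2\phi f_r+\psi f)\\
 &\quad+\int\Bigl((\phi'-\psi)f_t^2+(\phi'+\psi)f_r^2+\bigl(\psi U-(\phi U)'-\tfrac12\psi''\bigr)f^2\Bigr).
\end{aligned}
\end{equation}
For $\phi=r/(1+r)$ and $\psi=0$ we have $(\phi U)'\le C\jr^{-2}$. Hence
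\begin{equation}\label{v1}
 \|\jr^{-1}\partial f\|\les\|\jr^{-1}f\|+\|\partial f\|_{L^\infty L^2}+\|\jr Pf\|.
\end{equation}
Extend $z$ beyond $t_2$ with $F=0$, and apply \eqref{v1} to $f^s=a(\cdot+s)-a$ for $0<s\le\tau\le1$. Up to a negligible quantity, $\|\jr^{-1}\pt f^s\|\les\tau\mathsf X$. Since
\[
 a_t=\tau^{-1}f^\tau-\tau^{-1}\int_0^\tau\pt f^s\ud s
\]
and $\tau$ is arbitrary, Step~1 shows that $\|a_t\|_R$ is negligible for each fixed $R$.

Now fix $R_1$ with $U'\ge r^{-2}$ on $[R_1,\infty)$. Use \eqref{virial} with $f=a$, $\phi=\zeta(r/R_1)$ and $\psi=-\phi'$. We find
\[
 \|\jr^{-1}a\|^2\les\|a_t\|_{2R_1}^2+\|a\|_{2R_1}^2+\mathsf K^2+\mathsf X\|\jr Pa\|.
\]
Thus $\|\jr^{-1}a\|$ is negligible. By \eqref{v1} and Hardy's inequality, so is $\mathsf X$. This means $\mathsf X\les\mathsf K$.

\smallskip\noindent\emph{Step 3: Conclusion.}
The energy identity gives $\|z\|_{L^\infty\cE}^2\les\|z(t_1)\|_\cE^2+\|\jr F\|\mathsf X$, which bounds $\mathsf K$. Both diagonal potentials equal $2r^{-2}$ up to a function that is smooth at the origin. Hence \eqref{virial} and its analogue for $b$, with $\phi=1-\zeta$ and $\psi=0$, bound $\|r^{-3/2}z\|_1$. The flux density of $P$ through a null line is $(\partial_\pm a)^2+Ua^2$, so the energy identity for $P$ bounds $\|a\|_{\rm null}$.
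\end{proof}

\section{Decay Estimates for the Linearized Evolution}\label{sec:linear}

\subsection{The resolvent near the threshold}

Let $f_E$ and $g_E$ be the solutions of $u''+(E+2/r)u=0$ with
\[
 f_E=r+o(r),\qquad g_E=1-2r(\log2r+2\gamma-1)+o(r),\qquad r\to0,
\]
where $\gamma$ is Euler's constant. They are entire in $E$, and $g_Ef_E'-g_E'f_E=1$.

For $\Im E\ge0$ and $E\ne0$, put $\nu=(-E)^{-1/2}$ with $0\le\arg\nu\le\pi/2$, and $\xi=e^{2\pi i\nu}$. Thus $|\xi|\le1$. By \cite[13.2.9, 13.14.3]{DLMF}, the Whittaker function $\Gamma(1-\nu)W_{\nu,1/2}(2r/\nu)$ equals
\[
 g_E-2\bigl(\psi(1-\nu)-\log\nu+\tfrac1{2\nu}\bigr)f_E,\qquad\psi=\Gamma'/\Gamma.
\]
We insert $\psi(1-\nu)=\psi(\nu)+\pi\cot\pi\nu$ and multiply by $1-\xi$. The result is
\[
 j_E:=u_E^+-\xi u_E^-,\qquad u_E^\pm:=g_E+(\mathfrak r\pm2\pi i)f_E,\qquad\mathfrak r:=-2\bigl(\psi(\nu)-\log\nu+\tfrac1{2\nu}\bigr).
\]
The solution $j_E$ decays exponentially unless $E>0$. By Stirling's series, $\mathfrak r$ is Lipschitz in $E$ and vanishes at $E=0$. The expansion of the Hankel function at the origin shows that $u_0^\pm=u^\pm$.

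For $|E|\le E_0\ll1$, the functions $f_E$, $g_E$ and $e^{\pm i\sqrt{1+E}\,r}$ are $O(e^{r/10})$. Volterra iteration gives unique solutions of $(L-1-E)z=0$ that agree with $(f_E,0)$, $(g_E,0)$ and $(0,e^{\pm i\sqrt{1+E}\,r})$ up to $O(e^{-r/2})$. They are analytic in $E$. We denote the last two by $\mathbf e^\pm$, and the combinations corresponding to $u_E^\pm$ and $j_E$ by $\mathbf u^\pm$ and $\mathbf j$.

A solution is \emph{regular} if it is $O(r^2)$ at the origin. The regular solutions form a two-dimensional space that depends analytically on $E$.

\begin{lemma}\label{lem:resolvent}
Let $|E|\le E_0$ and $\Im E\ge0$. There is a unique regular solution of the form $\Psi_E=\mathbf u^--\fs_E\mathbf u^++\ft_E\mathbf e^+$, and $|\ft_0|^2=2\pi(1-|\fs_0|^2)>0$. For $\Im E>0$, the kernel of $(L-1-E)^{-1}$ is
\begin{equation}\label{res}
 \cG_E=\cG_E^0+\frac1{4\pi i}\,\frac{\xi}{1-\fs_E\xi}\,\Psi_E\otimes\Psi_E.
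\end{equation}
Here $\fs_E$, $\Psi_E$ and $\cG^0_E$ are Lipschitz in $E$ up to the real axis, locally uniformly in the space variables.
\end{lemma}

\begin{proof}
Let $E=0$. A regular solution has vanishing flux $\Im(\bar z\cdot z')$. The flux of $\alpha\mathbf u^++\alpha'\mathbf e^+$ is $2\pi|\alpha|^2+|\alpha'|^2$. The regular solutions are therefore transversal to the span of $\mathbf u^+$ and $\mathbf e^+$, and this persists for small $E$. This defines $\Psi_E$. It also defines the Green's function $\cG^0_E$ that is regular at the origin and lies in this span at infinity.

The flux of $\Psi_0$ is $2\pi(|\fs_0|^2-1)+|\ft_0|^2=0$. Suppose that $\ft_0=0$. Then the second component of $\Psi_0$ decays exponentially. Apply \eqref{identity} to the real and imaginary parts of $\cos(t)\Psi_0$, and integrate over a period and over $r>0$. All boundary terms vanish, and Lemma~\ref{lem:pos} gives $\Psi_0=0$, a contradiction. After shrinking $E_0$ we thus have $\sup|\fs_E|<1$.

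Let $f$ have compact support, so that $\cG_E^0f=\alpha\mathbf u^++\alpha'\mathbf e^+$ for large $r$. Green's identity gives $\int\Psi_E\cdot f=-4\pi i\alpha$. The function $\cG^0_Ef+\alpha''\Psi_E$ is square integrable when it is a combination of $\mathbf j$ and $\mathbf e^+$ for large $r$. This means $\alpha''=-\xi(\alpha-\fs_E\alpha'')$, which proves \eqref{res}.
\end{proof}

The kernel \eqref{res} is locally bounded up to the real axis. The spectrum of $L$ is therefore absolutely continuous near $1$, with density $\mathsf e_E=\pi^{-1}\Im\cG_{E+i0}$. We write $\one_R$ for the indicator function of $(0,R)$, and $\tau_R=\min\{R^{3/2},R|E|^{-1/2}\}$.

\begin{lemma}\label{lem:density}
For $R,R'\ge1$ and $0<|E|\le E_0$, the following bounds hold for the operator norm on $L^2$:
\[
 \|\one_R\mathsf e_E\one_{R'}\|\les(\tau_R\tau_{R'})^{\frac12},\qquad\|\one_R\partial_E\mathsf e_E\one_{R'}\|\les(\tau_R\tau_{R'})^{\frac12}\bigl(\tau_R+\tau_{R'}+|E|^{-\frac32}\bigr).
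\]
\end{lemma}

\begin{proof}
On compact sets, \eqref{res} gives $\mathsf e_E=O(1)$ and $\partial_E\mathsf e_E=O(|E|^{-3/2})$. The kernel $\mathsf e_E$ solves the homogeneous equation in each variable. It is thus a combination of tensor products of $\mathbf u^\pm$ and $\mathbf e^\pm$, whose coefficients obey the same two bounds. For $E<0$ only $\mathbf j$ and $\mathbf e^\pm$ occur, because $\bar{\mathbf j}=-\bar\xi\,\mathbf j$.

Let $\phi=u^\pm_E$ if $E>0$, and $\phi=j_E$ if $E<0$. It suffices to prove
\begin{equation}\label{coul}
 \|\phi\|_{L^2(1,R)}\les\tau_R^{\frac12},\qquad\|\partial_E\phi\|_{L^2(1,R)}\les\tau_R^{\frac12}\bigl(\tau_R+|E|^{-\frac32}\bigr).
\end{equation}
The Cauchy data of $\phi$ at $r=1$ are $O(1)$, and those of $\partial_E\phi$ are $O(|E|^{-3/2})$.

Let $p=E+2/r$. Consider $r\ge1$, and restrict to $r\le r_E:=1/|E|$ if $E<0$. There $p\simeq|E|+1/r$, and $|p^{-1/4}(p^{-1/4})''|\les r^{-3/2}$ is integrable. By the Liouville-Green transformation, every solution satisfies
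\[
 p^{\frac14}|\phi|+p^{-\frac14}|\phi'|\les|\phi(1)|+|\phi'(1)|.
\]
Since $(\pr^2+p)\partial_E\phi=-\phi$, variation of constants bounds the same expression for $\partial_E\phi$ by $|E|^{-3/2}+\int_1^rp^{-1/2}$. As $\int_1^Rp^{-1/2}\les\tau_R$, we obtain \eqref{coul} in this range.

For $E<0$ and $r=r_Ex\ge r_E$, consider a decaying solution of $|E|\phi_{xx}+(2/x-1)\phi=f$. Multiplying by $\bar\phi_x$ and by $\bar\phi$ and integrating over $x\ge1$ gives
\[
 \int\frac{2|\phi|^2}{x^2}\le D+2\int|f\phi_x|,\qquad\int\Bigl(|E||\phi_x|^2+\bigl(1-\tfrac2x\bigr)|\phi|^2\Bigr)\le D+\int|f\phi|,
\]
where $D$ is the value of $|\phi|^2+|E||\phi_x|^2$ at $x=1$. A combination of these yields $\|\phi\|_{L^2_x}^2\les D+|E|^{-1}\|f\|_{L^2_x}^2$.

For $j_E$ we have $f=0$ and $D\les r_E^{1/2}$. For $\partial_Ej_E$ we have $f=-r_Ej_E$ and $D\les r_E^{7/2}$. Their norms in $L^2(r_E,\infty)$ are therefore $O(r_E^{3/4})$ and $O(r_E^{9/4})$, as required.
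\end{proof}

\subsection{Decay and asymptotics near the threshold frequency}

Let $T\ge100$ and $\delta=T^{-7/20}$. For a real $\varphi\in C_c^\infty(0,1)$ we define the causal frequency cutoff
\[
 \Pi f(t)=\Pi_\varphi f(t)=\int_0^\infty\delta\varphi(\delta s)e^{-is}f(t-s)\ud s.
\]
It multiplies $e^{-i\omega t}$ by $\hat\varphi((\omega-1)/\delta)$, where $\hat\varphi(x)=\int\varphi(s)e^{ixs}\ud s$. It also satisfies $\Pi_\varphi(\pt+i)=\delta\,\Pi_{\varphi'}$. For $F$ supported in $t\ge1$ we set
\[
 \cS F(t)=\int_0^t\frac{\sin((t-s)\sqrt L)}{\sqrt L}F(s)\ud s,\qquad\|F\|_\cZ=\sum_R\int_0^\infty\bigl(R^{\frac34}+s^{\frac13}\bigr)\|F(s)\|_{L^2(r\sim R)}\ud s.
\]

\begin{proposition}\label{prop:linear}
For $1\le R\le T$ we have
\begin{equation}\label{lin1}
 \|\Pi\cS F\|_R\les T^{\frac13}\Lambda\,\|F\|_{L^1([0,T];L^2)},\qquad\|\Pi\cS F\|_R\les\Lambda\,\|F\|_\cZ.
\end{equation}
If $\int\varphi=1$, $F\in\cZ$ and $R$ is fixed, then
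\begin{equation}\label{lin2}
 \Bigl\|2\Pi\cS F-c_0\Bigl(\iint e^{is}\Psi\cdot F\ud r\ud s\Bigr)e^{-it}\Theta\Psi\Bigr\|_R=o\bigl(T^{-\frac13}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By Minkowski's inequality it suffices to prove \eqref{lin1} for a source $f$ that acts at a single time $s$, with $\|f\|_{L^2}=1$. Let $\chi$ be a cutoff to $|E|\le E_0$ that equals $1$ near $0$.

\smallskip\noindent\emph{Step 1: The first bound.}
For $\lambda\ge0$, the function $k=\one_{t>s}\sin((t-s)\sqrt\lambda)/\sqrt\lambda$ satisfies
\[
 (\lambda-1)\Pi k=\delta\varphi(\delta(t-s))e^{-i(t-s)}-\Pi(\pt^2+1)k.
\]
The operator $\Pi(\pt^2+1)$ is $\delta$ times an operator of the same type as $\Pi$. For $|\lambda-1|\gtrsim1$, iteration gives $|\Pi k|\les\delta\one_{0\le t-s\le1/\delta}+T^{-10}$. The part $(1-\chi(L-1))f$ thus contributes $O(1)$, and only $O(T^{-9})$ if $s\le T/4$.

For the part $\chi(L-1)f$, Plancherel's theorem in $t$ gives Kato's smoothing estimate \cite{Ka}, with constant $\sup_E\|\one_R\mathsf e_E\one_R\|^{1/2}\les R^{3/4}$. Unitarity gives the bound $T^{1/2}$. Since $\min\{R^{3/4},T^{1/2}\}\le T^{1/3}\Lambda$, the first bound follows.

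\smallskip\noindent\emph{Step 2: The second bound.}
Let $f$ be supported in $r\le R'$. By Step~1 we may assume that $s\le T/4$ and $R'\le T^{4/9}$. Up to $O(T^{-9})$, the function to be estimated is then
\begin{equation}\label{rep}
 i\int e^{-i(t-s)\omega}\,\hat\varphi\Bigl(\frac{\omega-1}\delta\Bigr)\chi(E)\,\mathsf e_Ef\ud\omega,\qquad E=\omega^2-1,\quad\omega>0.
\end{equation}
Put $\varrho_0=\max\{T^{-2/3},R^2T^{-2}\}$. The spectral projection of $f$ to $|E|\les\varrho_0$ has norm $O(\varrho_0^{1/2}R'^{3/4})$. By Step~1 it contributes $O(\Lambda R'^{3/4})$.

On a smooth dyadic piece $|E|\simeq\varrho\ge\varrho_0$, we integrate by parts once in $\omega$. Plancherel's theorem and Lemma~\ref{lem:density} give the bound
\[
 T^{-1}\varrho^{\frac12}(\tau_R\tau_{R'})^{\frac12}\bigl(\tau_R+\tau_{R'}+\varrho^{-\frac32}\bigr)\les T^{-1}R'^{\frac34}\tau_R^{\frac12}\bigl(R+R'+\varrho^{-1}\bigr).
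\]
Here $\tau_R\les\min\{R^{3/2},T\}$, so the terms with $R'$ and $\varrho^{-1}$ sum to $O(\Lambda R'^{3/4})$. The same holds for the term with $R$. Indeed, $\sum_\varrho\tau_R^{1/2}$ is $O(T^{1/2})$ if $R\ge T^{2/3}$, and $O(R^{3/4}\log(2T^{2/3}/R))$ otherwise.

\smallskip\noindent\emph{Step 3: Asymptotics.}
Since $|\Psi|\les\jr^{1/4}$, the integral in \eqref{lin2} is continuous on $\cZ$. By \eqref{lin1} and density, we may thus restrict $s$ and $R'$ to bounded sets. Insert $i\mathsf e_E=(2\pi)^{-1}(\cG_E-\overline{\cG_E})$ and \eqref{res} into \eqref{rep}, and put $x=1-\omega$. The terms with $\cG^0_E$ are Lipschitz in $x$. So are the terms with $\xi\one_{x<0}$, because $\xi=e^{-2\pi/\sqrt E}$ there. Together they contribute $O(\delta^{-1}T^{-1})$.

For $x>0$ we replace $\fs_E$, $\Psi_E$, $e^{is\omega}$ and $\hat\varphi$ by their values at $x=0$, and $\nu$ by $(2x)^{-1/2}$. The error in the integrand is $O(\delta^{-1}x+x^{1/2})$, with derivative $O(\delta^{-1}x^{-1/2}+x^{-1})$. Splitting at $x=T^{-2/3}$ as in Step~2, it contributes $O(\delta^{-1}T^{-1}\log T)$. There remains
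\[
 \frac{e^{-it}e^{is}}{8\pi^2i}\Bigl(\int\Psi\cdot f\Bigr)\Psi\sum_{q\ge1}\fs^{q-1}\int_0^\infty e^{i(tx+2\pi q(2x)^{-1/2})}\chi\ud x,
\]
together with a similar sum with $-q$ in the phase, which has no stationary points.

After the substitution $x=t^{-2/3}x'$, these are oscillatory integrals with large parameter $t^{1/3}$. The stationary point is at $2x=(2\pi q/t)^{2/3}$. The phase there equals $\frac32(2\pi q)^{2/3}t^{1/3}$, and its second derivative in $x$ is $3(2\pi q)^{-2/3}t^{5/3}$. Stationary phase yields the $q$-th term in \eqref{lin2}, with an error $O(q^C|\fs|^{q-1}t^{-7/6})$. The errors are summable because $|\fs|<1$.
\end{proof}

\section{The Transformed Equation}\label{sec:transformed}

We shift the initial time to $t_0=R_0+100$ and replace $y$ by $\zeta(t-t_0+1)y$. The new function, again called $y$, vanishes unless $t\ge t_0$ and $r\le t-100$. It solves
\[
 (\pt^2+L)y=N(y)+F^0.
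\]
Here $F^0$ has compact support and is $O(\eps)$, together with its derivatives. Since $L\Psi=\Psi$, an integration by parts gives
\begin{equation}\label{F0}
 \iint e^{is}\Psi\cdot F^0\ud r\ud s=e^{it_0}\int\Psi\cdot(y_1-iy_0)\ud r+O(\eps^2).
\end{equation}

\subsection{The Higgs field along null lines}

Let $n=-\sqrt2\,\zeta(r)ha^2/r$. Let $\bs$ be the forward solution of $\Box\bs=n$ with $\bs(t,0)=0$, and put $\beta(t)=\pr\bs(t,0)$. Then
\begin{equation}\label{bsharp}
\begin{gathered}
 \partial_+\bs=\int_r^\infty n(v-\rho,\rho)\ud\rho,\qquad\partial_-\bs=-\beta(u)+\int_0^rn(u+\rho,\rho)\ud\rho,\\
 \bs=\int_0^r(\partial_+\bs)(u+\rho,\rho)\ud\rho,\qquad\beta(t)=\int_0^\infty n(t-\rho,\rho)\ud\rho.
\end{gathered}
\end{equation}
We write $\cI_\pm f(s)=\int_{1/2}^\infty|f(s\mp\rho,\rho)|\ud\rho$, where $f$ is set to zero after the time $T$ under consideration.

With $\ell=e^{-r/2}|y|+|F^0|$, we have $|\Box b-n|\les e^{-r/2}\ell$ for $r\ge1/2$. We integrate along null lines, averaging the starting point of outgoing lines over $\rho\in[1/2,1]$. For $r\ge1$ this gives
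\begin{equation}\label{brays}
\begin{gathered}
 |\partial_+b|\les e^{-r/2}\cI_+\ell(v)+\cI_+[n\one_{\rho\ge r}](v),\qquad|\partial_-b|\les\cI_-\bigl[\ell+e^{-\rho/2}|\partial b|+|n|\bigr](u),\\
 |b|\les G(u)+\int_u^v\cI_+n,\qquad G(u):=\cI_-\ell(u)+\int_0^\infty e^{-\rho/2}\,\cI_+\ell(u+2\rho)\ud\rho.
\end{gathered}
\end{equation}

\subsection{Modulation of the scale}

The scaling symmetry of \eqref{ymh} shows that $L$ annihilates $(\sqrt2rW',r(rH)')$. We write this function as $(0,r)+\mathbf m$, where $\mathbf m=O(\jr^2e^{-r})$, and define
\[
 Y=(A,B):=y-(0,\bs)-\beta(t)\mathbf m,\qquad V:=\sqrt8\,\zeta(r)\,b/r.
\]
Then $Y=O(r^2)$ at the origin, $|V|\les\eps$, and
\begin{equation}\label{Yeq}
 (\pt^2+L)Y+(VA,0)=F,
\end{equation}
where
\begin{equation}\label{Fdef}
 F=F^0+(N_1+VA,\ N_2-n)-(\kappa,2\sigma^2)(\bs-r\beta)-\beta''\mathbf m.
\end{equation}
For $r\ge t$ we have $Y=-\beta\mathbf m$. This is exponentially small, and we do not mention this region again. The phase correction is defined by
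\[
 \theta(t)=\sqrt2\int_{t_0}^t\beta_0(s)\ud s,\qquad\beta_0(t)=\int_0^\infty\zeta\bigl(\rho\,t^{-\frac23}\bigr)\,n(t-\rho,\rho)\ud\rho,
\]
with $\theta=0$ for $t\le t_0$.

\section{Bootstrap Setup}\label{sec:bootstrap}

\begin{proposition}[Main bootstrap bounds]\label{prop:boot}
Let $M$ be sufficiently large, then $K$ sufficiently large, and then $\eps_0$ sufficiently small. Put $\eps_1=K\eps$. Suppose that for all $t_0\le T\le T_*$,
\begin{align}
 \sup_{1\le R\le T}\Lambda^{-1}\|a\|_R+T^{\frac13}\|\jr^{-5}b\|&\le\eps_1,\label{B1}\\
 \|\jr^{-1}(A_{tt}+A)\|_{T^{2/3}}+\|\jr^{-5}(B_{tt}+B)\|&\le\eps_1T^{-\frac45}.\label{B2}
\end{align}
Then both bounds hold with $\eps_1/2$ in place of $\eps_1$.
\end{proposition}

The left-hand sides are continuous in $T$ and vanish at $T=t_0$. The proposition therefore implies \eqref{B1} and \eqref{B2} for all $T$.

From now on we work under its hypotheses, with $\eps_1^2\le\eps$. Implicit constants may depend on $M$ and $R_0$, but not on $K$. We write $X_1\lea X_2$ if $X_1\les T^{C/M}X_2$ with an absolute constant $C$. The sizes of majorants are understood up to the same factor. At the end we choose $M$ so large that all these factors are at most $T^{1/1000}$.

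\section{Basic Bounds}\label{sec:basic}

\subsection{Higher derivatives}

By \eqref{B1},
\begin{equation}\label{basic}
 \|\jr^{-1}a\|\les\eps_1T^{-\frac13},\qquad\|n\|_{L^1L^1}\les\eps_1^2\sum_{R\le T}R^{-1}\Lambda^2\les\eps_1^2.
\end{equation}
In \eqref{brays} we thus have $\|G\|_{L^2}\les\eps_1$ and $\|\cI_+n\|_{L^1}\les\eps_1^2\log T$. The supremum of $r^{-1}\int_u^v\cI_+n$ over $1\le r\le T$ is therefore $O(\eps_1^2\log^2T)$ in $L^1_t$. On any subinterval of $[0,T]$ we obtain
\begin{equation}\label{Vf}
 \|Vf\|_*\les\eps_1\|f\|_{\rm null}+\log^2T\,\|f\|_{L^\infty L^2}.
\end{equation}

\begin{lemma}\label{lem:high}
For $|\alpha|\le M-5$ and $t\le T$, we have $|\partial^\alpha y|+|\partial^\alpha\bs|+|\partial^\alpha Y|+\|\partial^\alpha a(t)\|_{L^2}\les\eps(\log T)^{C_M}$.
\end{lemma}

\begin{proof}
We work on $[0,T]$. The function $\tilde y=(a,b-\zeta\bs)$ satisfies
\[
 (\pt^2+L)\tilde y=F^0+N-(0,\zeta n)+(0,2\zeta'\pr\bs+\zeta''\bs)-(\kappa,2\sigma^2)\zeta\bs.
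\]
Call a quantity \emph{controlled} if it is $O(\eps\log^CT)$. We show by induction on $k\le M$ that
\[
 \cN_k:=\|\pt^k\tilde y\|_X+\sum_\pm\|\cI_\pm\pt^kn\|_{L^2}
\]
is controlled. For $j<k$, the induction hypothesis controls $\pt^ja$ and $r^{-1/2}\pt^jy$ in $L^\infty$. By the differentiated versions of \eqref{bsharp} and \eqref{brays}, it also gives $\partial\pt^jb$ a majorant of controlled size on $r\ge1$.

By Cauchy-Schwarz along null lines,
\[
 \|\cI_\pm[r^{-1}\pt^ia\,\pt^ja]\|_{L^2}\les\|\pt^ia\|_{\rm null}\|\jr^{-1}\pt^ja\|,\qquad i\le j,\quad i+j=k.
\]
This is $O(\eps_1\cN_0)$ if $k=0$, and controlled if $k\ge1$. The other terms of $\pt^kn$ have the form $r^{-2}\pt^ia\,\pt^ja\,\pt^lb$ with $l\ge1$. Their contribution is controlled by placing $r^{-1}\pt^lb$ in $L^2L^2$. By \eqref{bsharp}, we obtain the same bounds for the $*$-norm of the terms that are linear in $\bs$.

It remains to estimate $\pt^k(N-(0,\zeta n))$ in the $*$-norm. Near the origin the terms are bounded by $r^{-2}|\pt^iy||\pt^jy|$ with $i\le j$, possibly times a further factor of lower order. We place $r^{-1/2}\pt^iy$ in $L^\infty$ and $r^{-3/2}\pt^jy$ in $L^2L^2$. The result is $O(\eps\cN_k)$ if $j=k$, and controlled otherwise. The terms on $r\ge1$ that contain $\sigma$ or have compact support, and the term $r^{-2}a^3$, are treated in the same way.

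For $j\ge1$, the norm $\|\pt^jb\,\pt^{k-j}a\|$ over $r\ge1$ is at most the size of the majorant times $\|\pt^{k-j}a\|_{\rm null}$. This is controlled. For $j=0$ we use \eqref{Vf}, noting that $\|\pt^ka\|_{L^\infty L^2}$ is controlled. In $r^{-2}ab^2$ we place the less differentiated factor $b/r$ in $L^\infty$ and argue likewise.

By Proposition~\ref{prop:led}, $\cN_k$ is at most $C\eps_1\cN_k$ plus a controlled quantity. This closes the induction. The function $b$ itself is controlled by \eqref{brays}. Spatial derivatives are recovered from the equation, using elliptic regularity on $\R^5$ near the origin. The bounds for $\bs$ and $Y$ follow from \eqref{bsharp}.
\end{proof}

Interpolation with Lemma~\ref{lem:high} shows that \eqref{B1} and \eqref{B2} remain true, with $\lea$, after a bounded number of differentiations. The same holds for every $\lea$-estimate in this section, by interpolation or by repeating its proof for the differentiated equations. We use this without comment. The number of derivatives needed does not depend on $M$. Near the origin, $r^{-2}y$ and $r^{-2}Y$ are bounded by second derivatives.

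We call $f$ a \emph{localized term} if $\|e^{r/2}f\|\lea\eps_1T^{-1/3}$. Examples are $\kappa y$ and $F^0$. On $r\ge1/2$ we have $|(\Box+1)a|\lea|a|/r$ up to a localized term. Hence
\begin{equation}\label{aR}
 [a]_R\lea\eps_1\Lambda.
\end{equation}

\subsection{Bounds on the Higgs field}

By Lemma~\ref{lem:ray} and \eqref{aR}, the restriction $n_R$ of $n$ to $\{t\in I_T,\ r\sim R\}$ satisfies
\begin{equation}\label{nR}
 \|\cI_\pm n_R\|_{L^p}\lea\eps_1^2R^{-2+\frac1p}\Lambda^2,\qquad p=1,2,\infty.
\end{equation}
An incoming line $v=s$ meets the support of $n$ only at times $t\simeq s$. An outgoing line $u=s$ lies in $r\ge t/2$ once $t\ge2s$, and each later dyadic interval $I_{T'}$ contributes $O(\eps_1^2T'^{-1+C/M})$. On $s\simeq T$ it follows that
\begin{equation}\label{In}
 \|\cI_\pm n\|_{L^2}\lea\eps_1^2T^{-\frac12},\qquad\|\cI_\pm n\|_{L^\infty}\lea\eps_1^2T^{-\frac23},
\end{equation}
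even if the null lines are continued up to $T_*$.

By \eqref{bsharp}, the bounds \eqref{In} also hold for $\beta$ and for $\jr^{-5}(y-Y)$. In particular, $a-A$ is a localized term. So is $\Box B$, by \eqref{Yeq}. Integrating along incoming lines, we see that $\partial_+B$ is a localized term as well.

\begin{lemma}\label{lem:higgs}
The following hold for $t\in I_T$.
\begin{enumerate}
\item $\|\jr^{-1}a\|_{L^2_r((0,T^{2/3});L^\infty_t)}+\|\jr^{-5}y\|_{L^\infty}\lea\eps_1T^{-17/30}$.
\item On $1\le r\le T/4$,
\[
 |B|+|\partial b|+|b|/r\le\fg,\qquad|b|\le\fg+r\,\fg^\flat(t).
\]
Here $\fg$ is a majorant of size $\eps_1T^{-1/3}$ with $\fg\lea\eps_1T^{-17/30}$, and $\|\fg^\flat\|_{L^2_t}\lea\eps_1T^{-1/2}$.
\item On $r\ge T/100$, each $f\in\{b,\bs,B\}$ satisfies $v|\partial_+f|+u|\partial_-f|\le\fg'$, where $\fg'$ is a majorant of size $\eps_1T^{2/3}$. Moreover, $|\partial V|\les\eps_1T^{-1}$ there, without any loss.
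\item For $R\le T^{2/3}/4$ we have $[a_r]_R\lea\eps_1\Lambda'$, where $\Lambda':=R^{1/4}T^{-1/3}+R^{7/8}T^{-17/30}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply \eqref{agmon} with $\delta=T^{-7/15}$ to $Y(\cdot,r)$. Then use \eqref{B1}, \eqref{B2} and the bounds for $y-Y$.

By (1), the functions $\cI_\pm\ell$ and $G$ are $\lea\eps_1T^{-1/3}$ in $L^2$ and $\lea\eps_1T^{-17/30}$ in $L^\infty$ on $s\simeq T$. Now (2) follows from \eqref{brays} and \eqref{In}, with $\fg^\flat$ a multiple of the maximal function of $\one_{s\simeq T}\cI_+n$. For $B$ we integrate the localized term $\partial_+B$ along outgoing lines.

On $r\ge T/100$, \eqref{nR} gives $|\partial_+f|\lea\eps_1T^{-1}$. Moreover, $|\partial_-f|$ is bounded by a function of $u$. On $u\simeq T'$ this function is $O(\eps_1T'^{-1/3+C/M})$ in $L^2$ and $O(\eps_1)$ in $L^\infty$. This proves (3).

On $[R/2,4R]$, the equation and \eqref{B2} bound $a_{rr}$ in $L^2L^2$ by $\eps_1(RT^{-4/5}+R^{-1}\Lambda)$, up to the usual loss. Interpolation with \eqref{B1} bounds $a_r$ by $\eps_1\Lambda'$. By (2), up to a localized term,
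\[
 R|(\Box+1)a_r|\lea|a_r|+(R^{-1}+T^{-17/30})|a|.
\]
This proves (4).
\end{proof}

The next lemma shows that $\bs$ varies slowly, although its source oscillates.

\begin{lemma}\label{lem:slow}
For $0\le r\le T/4$, the functions $\beta'$ and $r^{-2}\jr^{-20}(\bs-r\beta)$ are $\lea\eps_1^2T^{-2/3}$ in $L^1_t$ and $\lea\eps_1^2T^{-5/6}$ in $L^2_t$. Moreover,
\begin{equation}\label{beta0}
 \|\beta_0\|_{L^1_t}\les\eps_1^2,\qquad\|\beta_0\|_{L^\infty_t}+\|\beta_0'\|_{L^1_t}\lea\eps_1^2T^{-1}.
\end{equation}
If $T^{2/3}\le R\le T/4$, then on $1\le r\le R$ the function $\pt\bs$ has a majorant of size $\eps_1^2R^{1/2}T^{-1}$, and
\begin{equation}\label{flat}
 \|r^{-1}\bs-\beta_0\|_{L^1L^\infty}\lea\eps_1^2RT^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We use the identity
\[
 2\pt(a^2)=\partial_-\bigl(a^2-(\partial_+a)^2\bigr)+2\partial_+a\,(\Box+1)a
\]
and the bound $|h-1|+|h_t|\lea1/r$. They give
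\begin{equation}\label{nt}
 \pt n=\partial_-n_1+n_2,\qquad r|n_1|+r^2|n_2|\lea\one_{r\ge1}\bigl(a^2+|\partial a|^2+\ell^2\bigr).
\end{equation}
The derivative $\partial_-$ is tangential to incoming lines. Hence $|\pt\partial_+\bs|\le|n_1|+\cI_+n_2(v)$.

The part $r\sim R$ of $n_2$ contributes $\eps_1^2R^{-2}\Lambda^2$ to the $L^1$ norm of $\cI_+n_2$. These terms sum to $\eps_1^2T^{-2/3}$. For the $L^2$ norm we use Minkowski's inequality and place one factor in $L^2_rL^\infty_t$. If $R\le T^{1/3}$, Lemma~\ref{lem:higgs}(1) gives $\eps_1^2R^{-1/4}T^{-9/10}$. If $R\ge T^{1/3}$, Sobolev embedding in $t$ gives $\eps_1^2R^{-2}\Lambda^2\les\eps_1^2T^{-5/6}$.

The term $\jr^{-10}n_1$ obeys the asserted bounds by \eqref{B1} and Lemma~\ref{lem:higgs}(1). This proves the claim for $\beta'$. By \eqref{bsharp} it also bounds $\pt^2\bs$. The claim for $\bs-r\beta$ then follows from
\[
 \bs-r\beta=\int_0^r(r-\rho)(\pt^2\bs-n)\ud\rho.
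\]

The first two bounds in \eqref{beta0} follow from \eqref{basic} and \eqref{nR}. By \eqref{nt}, the $L^1$ norm of $\beta_0'$ is $\lea\eps_1^2\sum_{R\gtrsim T^{2/3}}R^{-2}\Lambda^2\lea\eps_1^2T^{-1}$.

For $R\ge T^{2/3}$, the function $\beta_R(s)=\int\zeta(\rho/R)n(s-\rho,\rho)\ud\rho$ obeys the same derivative bound. Let $G_R=\sum_\pm\cI_\pm[n\one_{\rho\le2R}]$. For $r\le R$, \eqref{bsharp} gives
\[
 \partial_+\bs=\beta_R(v)+O(G_R(v)),\qquad\partial_-\bs=-\beta_R(u)+O(G_R(u)),\qquad\beta_0=\beta_R+O(G_R).
\]
Both $G_R$ and $t\mapsto\int_{|s-t|\le R}|\beta_R'|$ are $\lea\eps_1^2R/T$ in $L^1$ and $\lea\eps_1^2R^{1/2}/T$ in $L^2$, the former by \eqref{nR}. This gives the majorant for $\pt\bs$. Since $r^{-1}\bs$ is an average of $\partial_+\bs$, it also gives \eqref{flat} on each dyadic range of $r$.
\end{proof}

\subsection{Remainder terms}

We call $f$ a \emph{remainder term} if
\[
 \|f\|_{L^1L^2(r\sim R)}\lea\eps_1^2R^{-2}\Lambda^2\quad\text{for all }R,\qquad\|f\|_*\lea\eps_1^2T^{-\frac56}.
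\]

\begin{lemma}\label{lem:rem}
The functions $F-F^0$ and $(\Box V)A$ are remainder terms. So is the product of a localized term with $y$ or $Y$.
\end{lemma}

\begin{proof}
The last assertion follows from \eqref{B1} and Lemma~\ref{lem:higgs}(1), since $\frac13+\frac{17}{30}>\frac56$. The last two terms of \eqref{Fdef} are covered by Lemma~\ref{lem:slow}. We have $\Box(b/r)=r^{-1}\Box b+2r^{-2}(b_r-b/r)$. All other terms are therefore supported in $r\ge1$ and bounded by
\[
 r^{-2}\bigl(a^2+|b|+|\partial b|\bigr)|a|.
\]
On $r\ge T/4$ this is $\lea\eps_1^2T^{-1}$ in $L^1L^2$. On $r\le T/4$ we use Lemma~\ref{lem:higgs}(2). Omitting powers of $\eps_1$, we have on $r\sim R$
\[
 \|r^{-1}\fg^\flat a\|_{L^1L^2}\lea T^{-\frac12}R^{-1}\Lambda,\qquad\|r^{-2}\fg a\|_{L^1L^2}\lea T^{-\frac13}R^{-2}\Lambda,\qquad\|r^{-2}a^3\|_{L^1L^2}\lea R^{-2}\Lambda^2.
\]
All three are at most $R^{-2}\Lambda^2$. The first is also $O(T^{-5/6})$, and so is the third if $R\ge T^{2/3}$.

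For the remaining $*$-norms we use $\jr^{-1}L^2L^2$. We have $\|r^{-1}\fg a\|\lea T^{-9/10}$. Lemma~\ref{lem:ray} and Sobolev embedding give $|a|\lea R^{-1/2}\Lambda$. For $R\le T^{2/3}$ we thus have $\|r^{-1}a^3\|\lea R^{-2}\Lambda^3\les T^{-5/6}$.
\end{proof}

\section{Weighted Energy Estimates}\label{sec:weighted}

\subsection{The commuted equations}

Let $P_V=\Box+U+V$ and $J=F_1-\kappa B$, so that $P_VA=J$. The operator $\Gamma_0=r\pr\pt+t(\pt^2+1)$ satisfies
\[
 P\Gamma_0=(\Gamma_0+2\pt)P-\tilde U\pt,\qquad\tilde U:=2(U-1)+rU'=O(\jr^{-1}).
\]
Its commutator with $V$ is too large, so we use instead
\[
 \Gamma=\Gamma_0+tV+\Omega\,\pt,\qquad\Omega:=-\tfrac12SV.
\]
Direct computation gives
\begin{align*}
 P_V(\Gamma_0+tV)A&=(\Gamma_0+2\pt+tV)J-\tilde UA_t-V_rZA-(ZV)A_r+(2\Omega_t+V_t+t\Box V)A,\\
 P_V(\Omega A_t)&=\Omega(J_t-V_tA)+(\Box\Omega)A_t+2\Omega_t(A_{tt}+A)-2\Omega_rA_{tr}-2\Omega_tA.
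\end{align*}
The terms $2\Omega_tA$ cancel. We set
\[
 z=\bigl(\Gamma A,\ (t-r)(B_{tt}+B)\bigr).
\]
Then $(\pt^2+L)z+(Vz_1,0)=\cF$, where
\begin{align*}
 \cF_1&=(\Gamma+2\pt)F_1+\bigl[\kappa z_2-(\Gamma+2\pt)(\kappa B)\bigr]-\tilde UA_t+\cR_1+\cR_2,\\
 \cF_2&=(t-r)(\pt^2+1)F_2+\kappa\bigl[z_1-(t-r)(A_{tt}+A)\bigr]+2\partial_+(B_{tt}+B),\\
 \cR_1&=-V_rZA-(ZV)A_r+2\Omega_t(A_{tt}+A)-2\Omega_rA_{tr},\\
 \cR_2&=(\Box\Omega)A_t+(V_t-\Omega V_t+t\Box V)A.
\end{align*}

\begin{lemma}\label{lem:forcing}
We have $\|\cF+(\one_{r\ge T/4}V_rZA,0)\|_*\lea\eps_1T^{1/6}$.
\end{lemma}

\begin{proof}
We omit powers of $\eps_1$. The coefficients of $\Gamma$ are $\lea T$, so the terms containing $F$ are bounded by Lemma~\ref{lem:rem}. In the two square brackets, the terms $t(\pt^2+1)$ cancel. What is left consists of localized terms and of remainder terms multiplied by $O(T)$. The last term of $\cF_2$ is localized.

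By \eqref{basic}, the terms $\tilde UA_t$ and $V_tA$ are $\lea T^{1/6}$ in $L^1L^2$. We have $\Box\Omega=-\frac12(S+2)\Box V$ and $|\Omega V_t|\lea Tr^{-2}|\partial b|$. The rest of $\cR_2$ is therefore covered by Lemma~\ref{lem:rem} and its proof.

On $r\ge T/4$, Lemma~\ref{lem:higgs}(3) gives $|ZV|+|\partial\Omega|\lea T^{-1}(1+\fg')$. By \eqref{bil} and \eqref{aR}, the last three terms of $\cR_1$ contribute $T^{-1}T^{2/3}T^{1/2}=T^{1/6}$ there.

On $r\sim R$ with $r\le T/4$ we have
\[
 |\cR_1|\lea\fg|A_t|+TR^{-1}\fg\bigl(|A_r|+|A_{tr}|+|A_{tt}+A|\bigr).
\]
The first term is $\lea T^{-1/3}\Lambda\les T^{1/6}$ in $L^1L^2$. In the second term we write $A_{tt}+A=A_{rr}+(\Box+1)A$ and distinguish three ranges.
\begin{itemize}
\item For $R\ge T^{2/3}/4$, \eqref{bil} and \eqref{aR} give $T^{2/3}R^{-1}\Lambda\les T^{1/6}$ in $L^1L^2$.
\item For $T^{2/9}\le R\le T^{2/3}/4$, \eqref{bil} and Lemma~\ref{lem:higgs}(4) give the bound
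\[
 T^{\frac23}R^{-1}\Lambda'=T^{\frac13}R^{-\frac34}+T^{\frac1{10}}R^{-\frac18}\les T^{\frac16}
\]
in $L^1L^2$.
\item For $R\le T^{2/9}$, we place $\fg$ in $L^\infty$. This gives $T^{13/30}\Lambda'\les T^{7/45}$ in $\jr^{-1}L^2L^2$.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{prop:weighted}
We have $\|z\|_X\lea\eps_1T^{1/6}$. The function $f=rZA$ satisfies $\|(f,\partial f)\|_{L^\infty L^2}\lea\eps_1T^{7/6}$.
\end{proposition}

\begin{proof}
Let $\cH(T)^2$ and $\cK(T)^2$ be the suprema over $t\le T$ of the coercive energies
\[
 \|z_t\|_{L^2}^2+\langle Lz,z\rangle+\int Vz_1^2\qquad\text{and}\qquad\int\bigl(|\partial f|^2+(U+V)f^2\bigr).
\]

\smallskip\noindent\emph{Step 1: The bound for $\cK$.}
We have
\[
 P_Vf=rZJ-r(ZU+ZV)A-2\pr ZA,\qquad\pr ZA=z_1+(1-\Omega)A_t+t(U-1)A-tJ.
\]
Apart from $z_1$ and $r(ZV)A$, all these terms are $\lea T\jr^{-1}|a|$, possibly with derivatives on $a$, or are localized terms multiplied by $O(T)$. By \eqref{basic} they are $\lea\eps_1T^{7/6}$ in $L^1L^2$.

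The same bound holds for $r(ZV)A$ and for $\one_{r\le T/4}V_tf$, by \eqref{bil} and Lemma~\ref{lem:higgs}(2),(3). On $r\ge T/4$ we use $|V_t|\les\eps_1/T$. The energy inequality yields
\[
 \cK(T)\le\cK(T/2)+C\eps_1\cK(T)+CT\cH(T)+C\eps_1T^{\frac76+\frac CM}.
\]
Iterating, we obtain
\begin{equation}\label{KH}
 \cK(T)\les T\cH(T)+\eps_1T^{\frac76+\frac CM}.
\end{equation}

\smallskip\noindent\emph{Step 2: The bound for $\cH$.}
By Lemma~\ref{lem:higgs}(3), the term $\one_{r\ge T/4}V_rZA$ is $O(\eps_1T^{-1}\cK(T))$ in $L^1L^2$. Proposition~\ref{prop:led}, \eqref{Vf}, Lemma~\ref{lem:forcing} and \eqref{KH} therefore give
\[
 \|z\|_X\lea\cH(T)+\eps_1T^{\frac16}.
\]
The time derivative of the energy of $z$ is $2\int\cF\cdot z_t+\int V_tz_1^2$. We have
\[
 \iint_{r\le T/4}|V_t|z_1^2\les\sum_\pm\|G_\pm\|_{L^2}\|z_1\|_{\rm null}\|\jr^{-1}z_1\|\lea\eps_1T^{-\frac13}\|z\|_X^2,
\]
where $G_\pm(t\pm r)$ are the bounds for $\partial_\pm b$ in \eqref{brays}. The region $r\ge T/4$ contributes $O(\eps_1\cH(T)^2)$. By \eqref{KH} and Young's inequality,
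\[
 \cH(T)^2\le\cH(T/2)^2+\tfrac1{10}\cH(T)^2+C\eps_1^2T^{\frac13+\frac CM}.
\]
Since $10/9<2^{1/3}$, iteration gives $\cH(T)\lea\eps_1T^{1/6}$. Both claims follow.
\end{proof}

\subsection{Improved local decay}

We have $t(A_{tt}+A)=z_1-rA_{tr}-tVA-\Omega A_t$. On $r\le T^{2/3}$ we use $\|A_{tr}\|_{T^{2/3}}\lea\eps_1T^{1/6}$ and $|tV|+|\Omega|\lea T^{13/30}$. Proposition~\ref{prop:weighted} then gives
\begin{equation}\label{improved}
 \|\jr^{-1}(A_{tt}+A)\|_{T^{2/3}}+\|\jr^{-5}(B_{tt}+B)\|\lea\eps_1T^{-\frac56}.
\end{equation}
Next, we define
\begin{equation}\label{Q}
 \cQ:=r^2A+(t^2-r^2)(A_{tt}+A)=t(z_1-tVA-\Omega A_t)-\pt(rZA)+rA_r.
\end{equation}
Since $|tV|+|\Omega|\lea T\jr^{-1}$, we have $\|\cQ\|\lea\eps_1T^{5/3}$. For $R\le T/4$ it follows that
\begin{equation}\label{improved2}
 \|A_{tt}+A\|_R\lea\eps_1\bigl(T^{-\frac13}+R^2T^{-2}\Lambda\bigr).
\end{equation}

\subsection{Energy in narrow cones}

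For $0<\mu\le1/8$, let $\chi_\mu=1-\zeta(r/(\mu t))$ and
\[
 \cM_\mu(t)=\int\chi_\mu\,\mathfrak e\ud r,\qquad\mathfrak e=|\partial A|^2+(U+V)A^2.
\]

\begin{lemma}\label{lem:cone}
If $\mu\ge T^{-1/3}$, the oscillation of $\cM_\mu$ on $I_T$ is $\lea\eps_1^2(\mu^{-1}T^{-5/6}+T^{-2/3})$. For $T^{13/18}\les R\le T$,
\begin{equation}\label{supmass}
 \|(A,A_t)\|_{L^\infty L^2(r\le2R)}\lea\eps_1RT^{-1},\qquad\|\cQ\|_{L^\infty L^2(r\sim R)}\lea\eps_1T^{\frac76}.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
 \cM_\mu'=\int\chi_\mu(2A_tJ+V_tA^2)-\int\pr\chi_\mu\Bigl(\frac rt\mathfrak e+2A_tA_r\Bigr)
\]
and
\[
 \frac rt\mathfrak e+2A_tA_r=\frac2tA_t\,ZA+\frac rt\Bigl(AJ-\frac12\Box(A^2)\Bigr).
\]
After integration in time, the terms with $J$ and $V_t$ are $\lea\eps_1^2T^{-2/3}$, by Lemma~\ref{lem:rem} and \eqref{bil}. The term with $\Box(A^2)$ is $\lea\eps_1^2T^{-1}$, after integration by parts. With $R=\mu T$, Proposition~\ref{prop:weighted} bounds the term with $ZA$ by
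\[
 (RT)^{-1}\cdot\eps_1\Lambda\cdot\eps_1R^{-1}T^{\frac53}\les\eps_1^2\mu^{-1}T^{-\frac56}.
\]

For $\mu\gtrsim T^{-5/18}$ the oscillation is $\lea\eps_1^2\mu^2$. By \eqref{B1}, so is the average of $\cM_\mu$. This gives the first bound in \eqref{supmass}, which for $R\gtrsim T$ is the energy bound. The second bound follows from the first, \eqref{Q} and Proposition~\ref{prop:weighted}.
\end{proof}

\section{Conclusion of the Proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

\subsection{Removal of the long-range potential}

We set $\tilde Y=(e^{i\theta(t)}A,\ e^{i\theta(t-r)}B)$.

\begin{proposition}\label{prop:normal}
There are functions $\tilde F$ and $\tilde G$, which do not depend on $T$ or $T_*$, such that
\[
 (\pt^2+L)\tilde Y=\tilde F+(\pt+i)\tilde G,\qquad\|\one_{t\le T_*}(\tilde F-F^0)\|_\cZ\les\eps_1^2,\qquad\|\tilde G\|_{L^1([0,T];L^2)}\lea\eps_1^2.
\]
\end{proposition}

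\begin{proof}
Call a term \emph{acceptable} if its restriction to $I_T$ has $\cZ$-norm $\lea\eps_1^2T^{-1/72}$. These bounds can be summed over dyadic $T$. Remainder terms are acceptable, because $(R^{3/4}+T^{1/3})R^{-2}\Lambda^2\les T^{-1/4}$. In what follows we omit the factor $\eps_1^2$.

\smallskip\noindent\emph{Step 1: The phase correction.}
With $V_0=2\theta'=\sqrt8\beta_0$, the two components of $(\pt^2+L)\tilde Y$ are
\begin{gather*}
 e^{i\theta(t)}\bigl[F_1-(V-V_0)A+iV_0(\pt+i)A+(i\theta''-\theta'^2)A\bigr]+\kappa\bigl(e^{i\theta(u)}-e^{i\theta(t)}\bigr)B,\\
 e^{i\theta(u)}\bigl[F_2+2i\theta'(u)\partial_+B\bigr]+\kappa\bigl(e^{i\theta(t)}-e^{i\theta(u)}\bigr)A.
\end{gather*}
By \eqref{beta0}, the terms with $\kappa$ and $\partial_+B$ are acceptable. So are $\theta''A$ and $\theta'^2A$, which are $\lea T^{-1}$ in $L^1L^2$. Up to such terms, $ie^{i\theta}V_0(\pt+i)A$ equals $(\pt+i)(ie^{i\theta}V_0A)$. We include $ie^{i\theta}V_0A$ in $\tilde G$. By Lemma~\ref{lem:rem}, only $e^{i\theta}(V-V_0)A$ remains.

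\smallskip\noindent\emph{Step 2: The perturbative part of the potential.}
Let $\zeta_1=\zeta(rt^{-13/18})$, $\zeta_2=\zeta(16r/t)$, and
\[
 V^\sharp=\sqrt8\bigl[\zeta_1(r^{-1}\bs-\beta_0)+\zeta_2r^{-1}B\bigr].
\]
Up to a localized term,
\[
 V-V_0-V^\sharp=\sqrt8\bigl[(\zeta-\zeta_1)(r^{-1}\bs-\beta_0)+(\zeta-\zeta_2)r^{-1}B\bigr].
\]
By \eqref{flat} and \eqref{supmass}, the first summand times $A$ has $\cZ$-norm
\[
 \lea T^{\frac{13}{24}}\,T^{-\frac5{18}}\,T^{-\frac5{18}}=T^{-\frac1{72}}.
\]
For the second summand, \eqref{bil} gives $(R^{3/4}+T^{1/3})R^{-1}T^{-1/3}\Lambda\les T^{-1/12}$.

\smallskip\noindent\emph{Step 3: The normal form.}
Put $\tilde V=e^{i\theta}V^\sharp(t^2-r^2)/r^2$ and $\tilde A=A_t-iA$. By \eqref{Q},
\begin{equation}\label{nf}
 e^{i\theta}V^\sharp A=e^{i\theta}r^{-2}V^\sharp\cQ+\tilde V_t\tilde A-(\pt+i)(\tilde V\tilde A).
\end{equation}
Let $r\sim R\gtrsim T^{13/18}$ and $\mu=R/T$. Then $\|V^\sharp\|_{L^1L^\infty}\lea\mu$. This follows from \eqref{flat}, and from Lemma~\ref{lem:high} if $R\gtrsim T$. By \eqref{supmass},
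\[
 \|\tilde V\tilde A\|_{L^1L^2}\lea\mu^{-2}\cdot\mu\cdot\mu=1,
\]
so we may include $\tilde V\tilde A$ in $\tilde G$. The first term on the right of \eqref{nf} has $\cZ$-norm
\[
 \lea R^{\frac34}\cdot\mu R^{-2}T^{\frac76}=T^{\frac16}R^{-\frac14}\les T^{-\frac1{72}}.
\]
For $\tilde V_t\tilde A$ there are four cases.
\begin{itemize}
\item If the derivative falls on $e^{i\theta}$, on a cutoff or on $t^2$, it produces a factor $T^{-1}$. The $\cZ$-norm is then $\lea T^{-1/4}$.
\item If it falls on $\beta_0$, then \eqref{beta0} and \eqref{supmass} give $R^{3/4}\mu^{-2}T^{-1}\mu=R^{-1/4}$.
\item If it falls on $\bs$ and $R\le T/8$, then Lemma~\ref{lem:slow} and \eqref{bil} give
\[
 R^{\frac34}\mu^{-2}R^{-1}\cdot R^{\frac12}T^{-1}\Lambda\les T^{\frac12}R^{-\frac34}\les T^{-\frac1{24}}.
\]
\item If it falls on $B$, or on $\bs$ with $R>T/8$, then $r\ge T/100$ and $|t^2-r^2|r^{-3}\les uT^{-2}$. Lemma~\ref{lem:higgs}(3) and \eqref{bil} give $T^{3/4}T^{-2}T^{2/3}T^{1/2}=T^{-1/12}$.\qedhere
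\end{itemize}
\end{proof}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
Fix $\varphi$ with $\int\varphi=1$, and let $c=1/100$. Let $\overline\Pi$ be the operator whose kernel is the complex conjugate of that of $\Pi$. Since $Y$ is real,
\[
 Y=2\Re\Pi Y-\Pi\overline\Pi Y+(1-\Pi)(1-\overline\Pi)Y.
\]
The multiplier of $\Pi\overline\Pi$ is $O(T^{-10})$. The operator $(1-\Pi)(1-\overline\Pi)$ is the composition of $\pt^2+1$ with a convolution whose kernel is supported in $[0,2/\delta]$ and whose multiplier is $O(\delta^{-1})$.

\smallskip\noindent\emph{Case 1: $R\le2T^{3/4}$.}
We use \eqref{improved} for $R\le T^{1/2}$, and \eqref{improved2} otherwise. In both ranges,
\[
 \delta^{-1}\|A_{tt}+A\|_R\lea\eps_1T^{-\frac1{40}}\Lambda.
\]
By \eqref{beta0}, commuting $e^{i\theta}$ with $\Pi$ produces a relative error $\lea(\delta T)^{-1}$. By \eqref{lin1},
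\[
 \|\Pi\cS(\pt+i)\tilde G\|_R=\delta\|\Pi_{\varphi'}\cS\tilde G\|_R\lea\eps_1^2T^{-\frac1{60}}\Lambda.
\]
Let $y^*=2\Re(e^{-i\theta(t)}\Pi\cS\tilde F)$. Taking \eqref{In} into account, we conclude that
\begin{equation}\label{key}
 \Lambda^{-1}\|a-y_1^*\|_R+T^{\frac13}\|\jr^{-5}(b-y_2^*)\|_{T^{3/4}}\les\eps_1T^{-c}.
\end{equation}
For the second component we used \eqref{improved} and $|\theta(t)-\theta(u)|\lea r/T$. By \eqref{lin1}, $\|y^*\|_R\les\eps\Lambda$. The energy bound handles $\jr^{-5}b$ on $r\ge T^{3/4}$. Hence
\begin{equation}\label{case1}
 \Lambda^{-1}\|a\|_R+T^{\frac13}\|\jr^{-5}b\|\les\eps+\eps_1T^{-c}.
\end{equation}

\smallskip\noindent\emph{Case 2: $2T^{3/4}\le R\le T$.}
Let $\mu=2R/T$ and $s=\mu^{-4}\le T$. We claim that
\begin{equation}\label{case2}
 \Lambda^{-1}\|a\|_R\les\eps+\eps_1s^{-c}.
\end{equation}
For $\mu\gtrsim1$ this is Lemma~\ref{lem:energy}. Otherwise consider the region $I_s\times(0,2s^{3/4})$, which contains the support of $\chi_\mu$ for $t\in I_s$. By \eqref{improved2}, \eqref{basic} and the equation, the $L^2$ norms of $A_{tt}+A$, $A_{rr}$ and $A/r$ there are $O(\eps_1)$. By \eqref{case1}, the $L^2$ norm of $A$ there is $O((\eps+\eps_1s^{-c})s^{1/4})$.

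The average of $\cM_\mu$ over $I_s$ is thus $O((\eps+\eps_1s^{-c})^2\mu^2)$. By Lemma~\ref{lem:cone}, its oscillation on $[s/2,T]$ is $O(\eps_1^2\mu^2s^{-1/12+C/M})$. Since $\chi_\mu=1$ on $I_T\times(0,R)$, this proves \eqref{case2}.

\smallskip\noindent\emph{Conclusion.}
In Case~1 put $s=T$. The energy bound shows that the left-hand sides of \eqref{case1} and \eqref{case2} are also $O(\eps s)$. Likewise, $T^{4/5}$ times the left-hand side of \eqref{B2} is $O(\eps_1T^{-c})$ by \eqref{improved}, and $O(\eps T^2)$ by Lemma~\ref{lem:high}. All these quantities are therefore bounded by
\[
 C\eps+C\min\{\eps s^2,K\eps s^{-c}\}\le C\eps\bigl(1+K^{\frac2{2+c}}\bigr),
\]
with $C$ independent of $K$. For large $K$ this is at most $K\eps/4$.
\end{proof}

\subsection{Asymptotics}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All the preceding estimates now hold for every $T$, with $\eps_1\simeq\eps$. The bound for $\theta$ follows from \eqref{beta0}. Put
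\[
 \cA=c_0\iint e^{is}\Psi\cdot\tilde F\ud r\ud s.
\]
By \eqref{key} and \eqref{lin2}, $\|y-y_\infty\|_R=o(T^{-1/3})$ for each fixed $R$.

By \eqref{improved}, \eqref{In} and the equation, both $y_{tt}+y$ and $(L-1)y$ are $\lea\eps T^{-1/2}$ in $\|\cdot\|_R$. The same holds for $y_\infty$, by \eqref{beta0} and since $|\Theta'|+|\Theta''|\les t^{-3/2}$. For functions $f$ that are regular at the origin,
\[
 \|\partial f\|_R\les\|f\|_{2R}+\|f_{tt}\|_{2R}+\|Lf\|_{2R}.
\]
We apply this to $y$ and to $y-y_\infty$ and sum over dyadic time intervals. This gives \eqref{thm1} and \eqref{thm2}.

Undoing the time shift multiplies $\cA$ by $e^{-it_0}$ and changes $\Theta$ by $O(t^{-3/2})$. Now \eqref{amp} follows from \eqref{F0} and Proposition~\ref{prop:normal}.

When $|y_\infty|^2$ is expanded, the off-diagonal terms oscillate at a rate of at least $t^{-2/3}$. They contribute $o(T^{-2/3})$ to the time integral. The diagonal terms give the first limit in \eqref{thm3}.

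Finally, $\partial_+b$ tends to zero along outgoing lines, and $\Box b$ is integrable along them by \eqref{In}. Hence $g$ exists, and for $\rho\ge1$,
\[
 2g(u)=\partial_-b(u+\rho,\rho)+\int_\rho^\infty\Box b(u+r,r)\ud r.
\]
By \eqref{B1} and \eqref{In}, the integral is $O(e^{-\rho/2}T^{-1/3})+o(T^{-1/3})$ in $L^2_u(I_T)$. We average over $\rho\in[R,R+1]$, apply \eqref{thm2}, and then let $R\to\infty$. This shows that
\[
 \bigl\|g-\Re\bigl(-i\cA\,\ft\,e^{-iu-i\theta(u)}\Theta(u)\bigr)\bigr\|_{L^2(I_T)}=o\bigl(T^{-\frac13}\bigr),
\]
which gives the second limit in \eqref{thm3}.
\end{proof}

\end{document}
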